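\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\def\PP{\mathbb{P}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\LL{\mathbb{L}}
\def\cO{\mathcal{O}}
\def\EE{\mathcal{E}}
\def\FF{\mathcal{F}}
\def\BB{\mathcal{B}}
\def\NN{\mathcal{N}}
\def\cA{\mathcal{A}}
\def\cS{\mathcal{S}}
\def\g{\mathfrak{g}}
\def\ft{\mathfrak{t}}
\def\fc{\mathfrak{c}}
\def\fn{\mathfrak{n}}
\def\ad{\mathrm{ad}\,}
\def\Ad{\mathrm{Ad}}
\def\Bun{\mathrm{Bun}_G}
\def\Hur{\mathrm{Hur}}
\def\Sing{\mathrm{Sing}\,}
\def\Mor{\mathrm{Mor}}
\def\pr{\mathrm{pr}_0}
\def\lra{\longrightarrow}

\begin{document}

\title{On exceptional components of the Andreotti--Mayer loci}
\author{Claude}
\date{Autonomous unpublished manuscript}
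\maketitle

\begin{abstract}
We study the Prym--Tyurin varieties of general covers of the projective line with Weyl group of type $E_6$, $E_7$ or $E_8$. In large dimension $g$ we show that their theta divisors are singular in codimension $8$, $10$ and $14$, and that they fill irreducible components of the Andreotti--Mayer loci, of dimension $2g+9$, $2g+11$ and $2g+13$, whose very general members are simple. The tangent cones at the double points span the conormal space to these components and lead to a constructive Torelli theorem.
\end{abstract}

\section{Introduction}

Let $(P,\Theta)$ be a complex principally polarized abelian variety of dimension $g$, and let $N_k\subset\cA_g$ be the locus where $\dim\Sing\Theta\geq k$. Andreotti and Mayer \cite{am} proved that Jacobians fill a component of $N_{g-4}$ and hyperelliptic Jacobians a component of $N_{g-3}$. Their method rests on the quadric tangent cones at the double points of $\Theta$. By Green's theorem \cite{green} these span the quadrics through the canonical curve, and so they recover a general curve. For Prym varieties and $N_{g-6}$ the corresponding results are due to Welters \cite{welt} and Debarre \cite{de1,de2}.

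\bigskip

Little else is known about the components of $N_k$ (see \cite{cg}). Gluing two abelian varieties along a small finite subgroup gives theta divisors which are singular in small codimension. But as far as we know, all the simple examples with $g$ large and $\Sing\Theta$ of bounded codimension have been Jacobians or Prym varieties.

\bigskip

In this paper we construct three further series, and carry out the theory of Andreotti, Mayer and Green for them. Let $W$ be the Weyl group of a root lattice $\Lambda$ of type $E_r$. Let $\Hur$ be the space of connected Galois $W$-covers $X\to\PP^1$, taken modulo $PGL_2$, which have $n=2g+2r$ branch points with reflections as local monodromies. It is irreducible \cite{ka2} of dimension $n-3$. Each cover has a principally polarized Prym--Tyurin variety $P$ of dimension $g$ (see \cite{ka1} and section 2.2). In types $A$ and $D$ the same construction gives Jacobians and Prym varieties. Each branch point determines a point $v_j\in\PP T_0P$, and we write $I(2)$ for the space of quadrics through $v_1,\dots,v_n$. We put
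$$c=8,\ 10,\ 14\qquad\text{for}\qquad r=6,\ 7,\ 8.$$
For all sufficiently large $g$ we prove the following.

\bigskip

{\bf (1)} For a general cover, $\Sing\Theta$ has dimension $g-c$ and has a single component $Z$ of that dimension. The tangent cone at a general point of $Z$ is a quadric of rank $c$, and these quadrics span $I(2)$. For a very general cover $P$ is simple (Theorem \ref{main1}).

\bigskip

{\bf (2)} The closure of the Prym--Tyurin locus is an irreducible component of $N_{g-c}$, of dimension $2g+2r-3$ (Theorem \ref{main2}).

\bigskip

{\bf (3)} A general cover can be reconstructed from $Z$ and $\Theta$. In particular $\Hur\to\cA_g$ is birational onto its image (Theorem \ref{main3}).

\bigskip

For $m=1$ and $m=2$, Jacobians and Prym varieties satisfy $\dim\Sing\Theta\geq g-2m-2$ and contain a curve of $m$ times the minimal class. Beauville and Debarre asked how such properties are related, with a view to stratifying $\cA_g$ \cite{bd,de3}. Type $E_6$ shows that for $m=3$ the first property does not imply the second, even for simple abelian varieties (Corollary \ref{minimal}).

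\bigskip

Our point of departure is Pauly's study \cite{pauly} of the tangent cones to theta divisors of rank-$2$ bundles, which ends by proposing other structure groups. We take an exceptional group $G$ and bundles on $\PP^1$. Abelianization, in the form of \cite{dg}, maps $P$ to the stack of $G$-bundles, and $\Theta$ is the pull-back of the divisor of nontrivial bundles. The tangent cones can then be computed by representation theory. To find their span we let the cover split completely and use theorems of Kostant and Broer on covariants.

Several ingredients have precedents. Polarizations were computed through abelianization by Lange and Pauly \cite{lp}. For $GL_n$ the strata that we use are the splitting loci of Larson \cite{la} and Cook-Powell and Jensen \cite{cj}, and the dimension count of section 4 is close to that of Larson and Vemulapalli \cite{lv}. Recovering a curve from the translates of $\Theta$ which contain $Z$ is an idea of Welters \cite{welt}. The closest work in type $E$ is \cite{adfio}, where $\Hur\to\cA_6$ is shown to be dominant for $E_6$.

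\section{Some constructions for Weyl group covers}

\subsection{Notation}

Let $G$ be simply connected of type $E_r$, with Lie algebra $\g$, maximal torus $T$, roots $\Phi$, and root vectors $e_\gamma$ and $f_\gamma=e_{-\gamma}$. We identify $\ft$ with $\ft^*$ so that $(\gamma,\gamma)=2$. If $h$ is the Coxeter number, then $|\Phi|=rh$ and $\sum_\gamma(\gamma,x)^2=2h(x,x)$. The group $W$ is transitive on ordered pairs of roots with a given scalar product, and each hyperplane $\gamma^\perp$ is spanned by roots.

Let $\eta$ be the highest root, $\alpha$ the simple root with $(\alpha,\eta)=1$, and $\eta'=\eta-\alpha$. For $i=0,1,2$ let $\lambda_i$ be the dominant weight which is a sum of two roots with scalar product $i$. Thus
$$(\lambda_0,\lambda_0)=4,\qquad\lambda_1=\eta+\eta',\qquad\lambda_2=2\eta,\qquad\eta<\lambda_0<\lambda_1<\lambda_2.$$
Adjacent dominant weights differ by a root \cite{st}, so every dominant $\mu\in\Lambda$ other than $0$ and $\eta$ satisfies $\mu\geq\lambda_0$.

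We write $K$ for the canonical bundle of $\PP^1$. A $G$-bundle on $\PP^1$ is isomorphic to the bundle $E_\mu$ induced by a unique dominant $\mu\in\Lambda$, and
$$\ad E_\mu=(\ft\otimes\cO)\oplus\bigoplus_\gamma e_\gamma\,\cO((\gamma,\mu)).$$
The corresponding stratum $\cS_\mu$ of the smooth stack $\Bun$ has codimension $h^1(\ad E_\mu)$. Its closure is the union of the $\cS_{\mu'}$ with $\mu'\geq\mu$ \cite{ra}. These closures are normal, because the Schubert varieties of finite codimension in the affine flag scheme are normal \cite{ks}. The nontrivial bundles form the divisor $\Theta_G=\overline{\cS}_\eta$, and the determinant of $R\Gamma(\ad E(-1))$ vanishes on $2h\,\Theta_G$, where $2h$ is the Dynkin index of $\g$ \cite{ls}.

\subsection{The Prym--Tyurin variety}

For a cover $\pi:X\to\PP^1$ in $\Hur$ we put
$$\LL=(\pi_*\ZZ\otimes\Lambda)^W,\qquad\fc=(\pi_*\cO_X\otimes\ft)^W,\qquad P=H^1(\fc)/H^1(\LL).$$
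The bundle $\fc$ has rank $r$, degree $-n/2$ and no sections, so $\dim P=g$.

\begin{lem}
The cup product on $H^1(\LL)$ induced by $(\ ,\ )$ is a principal polarization of $P$.
\end{lem}

\begin{proof}
Positivity is inherited from $H^1(X)$. Define $\LL'$ in the same way from the weight lattice $\Lambda^*$. The coinvariants $\Lambda/\ZZ\gamma$ of a reflection have no torsion, so Poincar\'e duality between $H^1(\LL)$ and $H^1(\LL')$ is perfect modulo torsion. Since $(\Lambda,\gamma)=\ZZ$, the quotient $\LL'/\LL$ is the constant sheaf $\Lambda^*/\Lambda$. It has no $H^1$ on $\PP^1$. Hence $H^1(\LL)\to H^1(\LL')$ is onto, with finite kernel.
\end{proof}

For $E_6$ this is Kanev's variety, as used in \cite{adfio}. Indeed the $27$ minuscule weights embed $\Lambda$ in $\ZZ^{27}$ and multiply the form by $6$, which is Kanev's exponent.

\subsection{The points $v_j$}

The cotangent space of $P$ is $H^0(\EE)$, where
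$$\EE=\fc^*\otimes K=(\pi_*\omega_X\otimes\ft)^W.$$
Near a branch point $z=0$ with monodromy $s_\gamma$, the bundle $\EE$ has a basis $\epsilon_1,\dots,\epsilon_r$, where $\epsilon_1$ is a multiple of $\gamma\,dz/\sqrt z$ and the others come from an orthonormal basis of $\gamma^\perp$. The coefficient of $\epsilon_1$ at the $j$-th branch point is a linear form $v_j\in T_0P$. The $v_j$ span $T_0P$, since $H^0(\fc\otimes K)=0$.

If $B$ is the branch divisor, the form $(\ ,\ )$ gives an exact sequence
$$0\lra S^2_0\EE\lra S^2\EE\lra K^2(B)\lra0.$$
The resulting map $S^2H^0(\EE)\to H^0(K^2(B))$ is the codifferential of $\Hur\to\cA_g$. This follows by taking $W$-invariants in the usual formula for the Torelli map. The residue of $(\omega,\omega')$ at the $j$-th branch point is a fixed nonzero multiple of $v_j(\omega)v_j(\omega')$. So the kernel of the codifferential is $I(2)$.

\begin{lem}\label{base}
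Assume that
\begin{equation}\label{gg}
\EE(-2)\ \text{and}\ S^2_0\EE\ \text{are globally generated.}
\end{equation}
Then $\Hur\to\cA_g$ is an immersion at $X$, and the base scheme of $I(2)$ consists of the $n$ distinct reduced points $v_j$.
\end{lem}

\begin{proof}
The map $S^2H^0(\EE)\to H^0(S^2\EE)$ is onto and $H^1(S^2_0\EE)=0$, which gives the first claim. The kernel of this map lies in $I(2)$ and cuts out the embedded scroll $\PP(\EE)$. On the scroll, $I(2)$ restricts onto $H^0(S^2_0\EE)$. Off $B$ the sheaf $S^2_0\EE$ has no base point. At a branch point, after scaling $\epsilon_1$, it is generated by the $\epsilon_i\epsilon_k$ with $i\neq k$ and the $z\epsilon_1^2-\epsilon_k^2$ with $k>1$. These define one reduced point.
\end{proof}

\subsection{The map to $\Bun$}

We work in the analytic topology. A {\em Cartan field} on a $G$-bundle $E$ is a subbundle of $\ad E$ which, in suitable local trivializations and coordinates, equals either $\ft$ or $\gamma^\perp\oplus\CC(e_\gamma+zf_\gamma)$. Its monodromy defines a $W$-cover $X$, which we assume connected. Since $e_\gamma+zf_\gamma$ is conjugate to $\sqrt z\,\gamma$, the subbundle is identified with $\fc$. A Cartan field deforms holomorphically with the branch points: replace $z$ by $z-t$ in the local model, and reglue on an annulus by an element of $T$.

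Let $J$ be the sheaf of automorphisms of $E$ centralizing $\fc$. Its fibres are connected, because $\ker\gamma\subset T$ is connected. So the exponential gives an exact sequence $0\to\LL\to\fc\to J\to1$. As $H^2(\LL)=\Lambda_W=0$, we obtain $H^1(J)=P$. Twisting $E$ by the torsor $p\in P$ gives a bundle $E_p$ with the same Cartan field. Locally on $P$ this defines a holomorphic map
$$f:P\lra\Bun,\qquad p\longmapsto E_p.$$
Its codifferential is the restriction map
$$\rho:H^0(\ad E_p\otimes K)\lra H^0(\EE).$$
Thus $f$ is smooth at $p$ if and only if $\rho$ is injective, that is, $H^1(\ad E_p/\fc)=0$.

\begin{lem}\label{theta}
If some $E_p$ is trivial, then $\Theta=f^{-1}(\Theta_G)$ is a theta divisor for the principal polarization.
\end{lem}

\begin{proof}
The adjoint bundles form a global family on $P\times\PP^1$. By Grothendieck--Riemann--Roch, $2h[\Theta]=-\int_{\PP^1}\mathrm{ch}_2(\ad E)$. On $X$ the Cartan field lies in a family of Borel subalgebras. So the pull-back of $\ad E$ to $P\times X$ has a filtration whose quotients are $\ft\otimes\cO$ and one line bundle for each root $\gamma$. Up to a class from $X$, this line bundle has Chern class $(\gamma,\kappa)$, where $\kappa\in H^1(P)\otimes H^1(X,\Lambda)$ is the tautological class. Hence $\mathrm{ch}_2=h(\kappa,\kappa)$ and $[\Theta]=-\frac1{2|W|}\int_X(\kappa,\kappa)$. This is the class of the cup product on $H^1(\LL)$.
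\end{proof}

\section{Tangent cones to $\Theta_G$}

The cotangent space to the versal deformation of $E_\mu$ is
$$H^0(\ad E_\mu\otimes K)=\bigoplus_\gamma e_\gamma\,H^0(\cO((\gamma,\mu)-2)).$$
We write elements of its symmetric square as symmetric sections on $\PP^1\times\PP^1$, with coordinates $z,w$.

\begin{prop}\label{cones}
The singular locus of $\Theta_G$ is $\overline{\cS}_{\lambda_0}$, which has codimension $c$. The bundles $E_{\lambda_i}$ are double points, with the following tangent cones.
\begin{enumerate}
\item For $\lambda_0$: a quadric $\Xi=\sum c_\gamma\,e_\gamma e_{\lambda_0-\gamma}$ of rank $c$. The sum is over the roots with $(\gamma,\lambda_0)=2$, and all $c_\gamma=c_{\lambda_0-\gamma}$ are nonzero. Moreover $\Xi\in S^2\g$ is a highest weight vector.
\item For $\lambda_1$: the quadric $(z-w)(e_\eta\otimes e_{\eta'}-e_{\eta'}\otimes e_\eta)$.
\item For $\lambda_2$: the quadric $(z-w)^2\,e_\eta\otimes e_\eta$.
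\end{enumerate}
\end{prop}

\begin{proof}
The torus $T$ acts on the determinants of $H^0$ and $H^1$ of $\ad E_\mu(-1)$ with weights $h\mu$ and $-h\mu$. So the leading term of a local equation of $\Theta_G$ at $E_\mu$ has weight $\mu$. In particular it is not linear unless $\mu$ is a root. At $E_\eta$ the divisor is smooth, being reduced with dense stratum $\cS_\eta$.

We have $(\gamma,\lambda_0)\leq2$ for every root, with equality exactly when $\lambda_0-\gamma$ is a root, necessarily orthogonal to $\gamma$. The number of such roots is $h^1(\ad E_{\lambda_0})$. It equals the number of ordered orthogonal pairs of roots divided by the number of vectors of norm $4$, namely
$$72\cdot30/270=8,\qquad126\cdot60/756=10,\qquad240\cdot126/2160=14.$$

The quadratic term spans a line which is stable under $\mathrm{Aut}(E_\mu)$ and under the group $SL_2$ acting on $\PP^1$. The weights $\lambda_1$ and $\lambda_2$ are sums of two roots in only one way. So in each case the quadratic term has the stated form, and it remains to see that the coefficients are nonzero.

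Write $\lambda_i$ as a sum of two roots. These generate a subgroup $SL_2\times SL_2$, $SL_3$ or $SL_2$. Each factor has Dynkin index $1$ in $G$, so $\Theta_G$ restricts to the determinantal divisor $h^0(V(-1))>0$ of the standard bundle $V$ of the subgroup. Its quadratic term is the determinant of the cup product $H^0(V(-1))\to H^1(V(-1))$. This is the determinant of a generic diagonal, a generic, or a generic symmetric $2\times2$ matrix respectively, and so it is nonzero.

Finally, the values of $\mathrm{Aut}(E_{\lambda_0})$ at a point contain a Borel subgroup. Hence $\Xi$ is a highest weight vector.
\end{proof}

Let $Z=f^{-1}(\overline{\cS}_{\lambda_0})$, and let $q_p\in S^2H^0(\EE)$ be the Hessian of $\Theta$ at $p\in Z$. If $p$ has type $\lambda_i$, then $q_p$ is the image under $\rho$ of the quadric above. We record three sections:
\begin{equation}\label{sigma}
\begin{array}{lll}
\sigma_0=q_p(z,z)&\in H^0(S^2\EE)&\text{in type }\lambda_0,\\
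\sigma_1=\rho(e_\eta)\wedge\rho(e_{\eta'})&\in H^0(\Lambda^2(\EE(-1)))&\text{in type }\lambda_1,\\
\sigma_2=\rho(e_\eta)&\in H^0(\EE(-2))&\text{in type }\lambda_2.
\end{array}
\end{equation}
In the last case $q_p=(z-w)^2\sigma_2(z)\otimes\sigma_2(w)$.

\section{A family of Higgs fields}

Write $g+r=d|\Phi^+|-\delta$ with $0\leq\delta<|\Phi^+|$. From now on we assume
$$d\geq rh^2,$$
which holds for $g\geq r^2h^3/2$. We have made no attempt to lower this bound.

\subsection{Covers near a split cover}

Let $\chi:\g\to\CC^r$ be given by basic invariants, of degrees $d_k$. Put $\BB=\bigoplus H^0(\cO(dd_k))$, so that $\dim\BB=d(|\Phi^+|+r)+r$. Choose $a\in\ft\otimes H^0(\cO(d))$ such that the polynomials $\gamma(a)$, for $\gamma>0$, have $d|\Phi^+|$ distinct zeros in all, none at $\infty$. We call the zeros of $\gamma(a)$ the {\em nodes of type} $\pm\gamma$. Fix a set $Y$ of $\delta$ nodes and put $b_0=\chi(a)$.

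Let $\BB_Y$ be a small neighbourhood of $b_0$ in the set of $b\in\BB$ whose discriminant vanishes doubly on $Y$. The discriminant hypersurface is smooth at the values of $b_0$ at the nodes. Also $\BB$ surjects onto the $1$-jets at $Y$ and any one further point. So $\BB_Y$ is smooth of codimension $2\delta$. By Sard's theorem, for general $b\in\BB_Y$ every node outside $Y$ splits into two simple zeros.

Let $X_b$ be the pull-back of $\ft\to\ft/W$ by $b$, normalized over $Y$. These curves form a flat family. The bundles $\EE_b=(\pi_*\omega_{X_b}\otimes\ft)^W$ and $S^2_0\EE_b$ vary holomorphically with $b$. For general $b$ the cover has $2(d|\Phi^+|-\delta)=n$ branch points and every reflection occurs as a monodromy, so $X_b\in\Hur$.

Let $M_\mu$ be the set of $\varphi\in H^0(\ad E_\mu(d))$ such that $\chi(\varphi)\in\BB_Y$, and $\varphi$ is semisimple on $Y$ and regular elsewhere. Near $y\in Y$ we may conjugate $\varphi$ into the centralizer of $\varphi(y)$. Its $\mathfrak{sl}_2$-part is then $z-y$ times a regular semisimple element. So near $y$ the field $\varphi$ is conjugate to a $\ft$-valued function. Off $Y$ its centralizer is spanned by the gradients of the basic invariants \cite{ko}. It follows that the saturated centralizer $\fc\subset\ad E_\mu$ satisfies $\fc^*\otimes K=\EE_b$, where $b=\chi(\varphi)$. In particular $\rho$ and the sections \eqref{sigma} are defined for all such $\varphi$, and depend holomorphically on it.

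If $X_b\in\Hur$, then $\fc$ is a Cartan field. Any two such pairs $(E,\varphi)$ over $b$ are locally isomorphic, and their sheaf of automorphisms is $J$. So once a pair exists, the isomorphism classes of pairs over $b$ are the points of $P$.

\begin{lem}\label{smooth}
If $\mu$ is dominant and $(\eta,\mu)\leq d-\delta+1$, then $M_\mu$ is smooth. The map $\chi:M_\mu\to\BB_Y$ is a submersion at $\varphi$ if and only if $\rho$ is injective.
\end{lem}

\begin{proof}
The semisimple elements whose centralizer has semisimple rank $1$ form a submanifold of $\g$. Its tangent space is the orthogonal complement of the $\mathfrak{sl}_2$ in the centralizer. By hypothesis $H^1(\ad E_\mu(d-\delta))=0$, so evaluation on $Y$ is onto. Hence $M_\mu$ is smooth, with tangent space $H^0(\mathcal T)$, where $\mathcal T\subset\ad E_\mu(d)$ is the subsheaf of sections whose $\mathfrak{sl}_2$-part vanishes on $Y$. Also $H^1(\mathcal T)=0$.

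Let $\mathcal T'\subset\bigoplus\cO(dd_k)$ be the subsheaf on which the differential of the discriminant vanishes doubly along $Y$. Then $H^0(\mathcal T')$ is the tangent space of $\BB_Y$. The sequence
$$0\lra\ad E_\mu/\fc\xrightarrow{\ [\varphi,\cdot]\ }\mathcal T\xrightarrow{\ d\chi\ }\mathcal T'\lra0$$
is exact. Off $Y$ this holds because $\varphi$ is regular. At a point of $Y$ of type $\gamma$, take $\varphi$ to be $\ft$-valued. The image of $[\varphi,\cdot]$ is then the sum of the root components of $\mathcal T$. The $\ft$-component maps isomorphically onto $\mathcal T'$, as one sees by using $\gamma^\perp$ and $\gamma^2$ as coordinates on $\ft/W$. So the cokernel of $d\chi$ on sections is $H^1(\ad E_\mu/\fc)$.
\end{proof}

\begin{prop}\label{petri}
For almost every $b\in\BB_Y$, the map $f$ is smooth outside a closed subset of $P$ of codimension greater than $2c$.
\end{prop}

\begin{proof}
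By Sard's theorem and Lemma \ref{smooth}, for almost every $b$ the map $f$ is smooth at all points of type $\mu$ with $(\eta,\mu)\leq d-\delta+1$. For any other $\mu$, the contribution of the root $\eta$ shows that
$$h^1(\ad E_\mu)-h^1(\ad E_\mu(d))\geq d-\delta.$$
For almost every $b$, the fibre of $M_\mu$ over $b$ has dimension at most $h^0(\ad E_\mu(d))-\dim\BB_Y$. The group $\mathrm{Aut}(E_\mu)$ acts on it with finite stabilizers, since $H^0(\fc)=0$. So the points of type $\mu$ in $P$ form a set of dimension at most
$$h^0(\ad E_\mu(d))-h^0(\ad E_\mu)-\dim\BB_Y\leq d\dim G-(d-\delta)-\dim\BB+2\delta.$$
The right side equals $g-(d-4\delta)$, and $d-4\delta>2c$.
\end{proof}

\subsection{Triangular Higgs fields}

Let $\mu$ be one of the $\lambda_i$. Consider the fields
$$\varphi=a+\xi,\qquad\xi=\sum_{\gamma>0}\xi_\gamma f_\gamma,\qquad\xi_\gamma\in H^0(\cO(d-(\gamma,\mu))).$$
They satisfy $\chi(\varphi)=b_0$. Let $\NN$ be the set of $\xi$ for which $\varphi$ is semisimple on $Y$. The semisimple elements of $a(y)+\fn^-$ form one orbit of the lower unipotent group $N^-$, and evaluation on $Y$ is onto. So $\NN$ is smooth and irreducible. Its tangent space at $0$ is given by the vanishing of each $\xi_\gamma$ at the points of $Y$ of type $\gamma$.

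There is a unique $U\in N^-(\CC(z))$ with $\varphi=\Ad(U)a$. Near a node of type $\gamma$, a holomorphic $N^-$-valued function conjugates $\varphi$ to $a+uf_\gamma$. If $\xi\in\NN$, then $u$ vanishes at the nodes in $Y$, so $U$ is regular there.

We identify $\EE_{b_0}$ with a sheaf of rational $\ft$-valued forms by restricting to the sheet $a$ of $X_{b_0}$. Let $\pr$ denote projection to the zero weight space. Then
\begin{equation}\label{rho}
\rho(e_\gamma)=\pr(U^{-1}e_\gamma)=\frac{\xi_\gamma}{\gamma(a)}\,\gamma+(\text{terms of higher degree in }\xi).
\end{equation}

\begin{lem}\label{tri}
For general $\xi\in\NN$ we have $a+\xi\in M_\mu$, and $\chi$ is a submersion there.
\end{lem}

\begin{proof}
Both conditions are Zariski open. Take $\xi$ near $0$ on an arc in $\NN$ with general tangent vector. At a node of type $\gamma$ outside $Y$, the value of $u$ is $\xi_\gamma$ to first order, so it is nonzero and $\varphi$ is regular. By \eqref{rho} the leading term of $\rho(\sum p_\gamma e_\gamma)$ is $\sum p_\gamma\xi_\gamma\gamma/\gamma(a)$. If it vanishes, then each $p_\gamma$ has at least $d-\delta$ zeros, while $\deg p_\gamma\leq2$. Hence $\rho$ is injective.
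\end{proof}

\section{The span of the tangent cones}

\subsection{Covariants}

For a $W$-module $\Gamma$, let $\FF^0_\Gamma$ be the sheaf of $\Gamma$-valued rational functions having at most simple poles at the nodes, with residue in the $(-1)$-eigenspace of $s_\gamma$ at a node of type $\gamma$. Let $\FF_\Gamma\subset\FF^0_\Gamma$ be the subsheaf with no poles on $Y$. If $S^2_0\ft$ denotes the traceless part of $S^2\ft$, then at $b_0$
\begin{equation}\label{sheaves}
S^2_0\EE=\FF_{S^2_0\ft}(-4),\qquad\Lambda^2(\EE(-1))=\FF_{\Lambda^2\ft}(-6),\qquad\EE(-2)=\FF_\ft(-4).
\end{equation}

Let $F_1,\dots,F_l$ be a homogeneous basis of the free module $\Mor_W(\ft,\Gamma^*)$ over $\CC[\ft]^W$, with degrees $k_j$. At a point lying on the single wall $\gamma^\perp$, the $F_j$ generate the $(+1)$-eigenspace of $s_\gamma$ and $\gamma$ times the $(-1)$-eigenspace. Pairing with the $F_j(a)$ therefore gives
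\begin{equation}\label{split}
\FF^0_\Gamma\cong\bigoplus_j\cO(dk_j).
\end{equation}
If $\Gamma^W=0$, then all $k_j\geq1$, and so $H^1(\FF_\Gamma(-7))=0$. It follows that the bundles \eqref{sheaves} are globally generated and have no $H^1$, and that this persists for $b$ near $b_0$. In particular \eqref{gg} holds.

We use two theorems about a module $V$ of the adjoint group.
\begin{itemize}
\item (Broer \cite{br}) If twice a root is not a weight of $V$, then restriction $\Mor_G(\g,V)\to\Mor_W(\ft,V^T)$ is an isomorphism.
\item (Kostant \cite{ko}) The members of a basis of the free module $\Mor_G(\g,V)$ take linearly independent values at every regular element of $\g$.
\end{itemize}

\begin{lem}\label{cov}
Let $V$ be irreducible, with highest weight vector $v$ of weight $\nu\in\{\eta,\lambda_0,\lambda_1\}$, and put $k=(\nu,\mu)$. Then $V^T$ has no $W$-invariants, and the sections $\Omega(\xi)=\pr(U^{-1}v)$, for $\xi\in\NN$, span $H^0(\FF_{V^T}(-k))$.
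\end{lem}

\begin{proof}
Since $(\nu,\nu)<8$, Broer's theorem applies to $V$ and $V^*$. In degree $0$ it gives the first claim. Put $\Gamma=V^T$ and extend the $F_j$ to covariants $\g\to V^*$. In the coordinates \eqref{split},
$$\Omega(\xi)=\big(\langle v,F_j(a+\xi)\rangle\big)_j.$$
So $\Omega(\xi)$ is a section of $\FF^0_\Gamma(-k)$. It is regular on $Y$ because $U$ is. Let $R$ be the span of the $\Omega(\xi)$, and let $m\leq2h-3$ be the height of $\nu$.

{\em Step 1: $R$ contains $H^0(\FF^0_\Gamma(-k)(-mY))$.} The polynomials $\langle v,F_j\rangle$ are linearly independent on $\fn^-$. Indeed, suppose that $\langle v,F\rangle$ vanishes on $\fn^-$ for a linear combination $F$ of the $F_j$. The $N^-$-orbit of $v$ spans $V$, so $F$ itself vanishes on $\fn^-$. As $\fn^-$ contains regular elements, Kostant's theorem shows that the combination is trivial.

Now expand
$$\Omega(\xi)=\sum_MM(\xi)\,C_M(a),$$
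where $M$ runs over the monomials of weight $\nu$ in the $\xi_\gamma$. The $j$-th entry of $C_M$ is a form of degree $k_j-\deg M$ on $\ft$. By what we just proved, the vectors $C_M(0)$ span $\CC^l$. By Nakayama's lemma the $C_M$ define a surjection of graded free $\CC[\ft]$-modules, which must split. So we obtain a split surjection
\begin{equation}\label{surj}
(C_M(a)):\ \bigoplus_M\cO(d\deg M)\lra\FF^0_\Gamma.
\end{equation}
All $\xi$ vanishing on $Y$ lie in $\NN$. Scaling the $\xi_\gamma$ independently shows that each term $M(\xi)C_M(a)$ then lies in $R$. For these $\xi$, the polynomials $M(\xi)$ span all sections of $\cO(d\deg M-k)$ which vanish to order $\deg M$ on $Y$. Since $\deg M\leq m$, twisting \eqref{surj} by $\cO(-k)(-mY)$ proves Step 1.

{\em Step 2: $R$ surjects onto $\FF_\Gamma/\FF^0_\Gamma(-mY)$.} Choose a holomorphic germ $U_y$ with values in $N^-$ at each $y\in Y$. As $d-4\geq m\delta$, there is a $\xi$ with $a+\xi\equiv\Ad(U_y)a$ modulo $(z-y)^m$ for all $y$. This $\xi$ lies in $\NN$, and at $y$ we have $\Omega(\xi)\equiv\pr(U_y^{-1}v)$ modulo $\FF^0_\Gamma(-mY)$. The choice $U_y=1$ gives $0$, so we may treat the points $y$ one at a time.

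Write $U_y^{-1}=\prod_\gamma\exp(p_\gamma f_\gamma)$ with arbitrary germs $p_\gamma$. By the Poincar\'e--Birkhoff--Witt theorem, $\pr(U_y^{-1}v)$ is a sum of distinct nonconstant monomials in the $p_\gamma$, with coefficients spanning $V^T$. The values of each monomial span $\cO_y$. So these germs span $V^T\otimes\cO_y$, which is the stalk of $\FF_\Gamma$.
\end{proof}

\begin{cor}\label{linear}
The sections $\sigma_0$ always lie in $H^0(S^2_0\EE)$. At $b_0$, as $\xi$ varies in $\NN$, the sections $\sigma_0$, $\sigma_1$, $\sigma_2$ span the global sections of the three bundles \eqref{sheaves} respectively.
\end{cor}

\begin{proof}
We apply Lemma \ref{cov} with $\mu=\lambda_0,\lambda_1,\lambda_2$ to the modules generated by $v=\Xi$, $e_\eta\wedge e_{\eta'}$, $e_\eta$. The third case is immediate. In the first two, $\sigma_i$ is the image of $\Omega(\xi)$ under the projection $V^T\to\ft\otimes\ft$. Surjections of $W$-modules split, so it is enough to find the image of this projection.

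For $\lambda_1$ the image contains $\eta\wedge\eta'$, which comes from $f_\eta f_{\eta'}v$. So it is the irreducible module $\Lambda^2\ft$.

For $\lambda_0$ the image is traceless, because $V^T$ has no invariants. This also proves the first claim, since off the branch points $\sigma_0$ is the projection of a $G$-translate of $\Xi$. The image contains $\gamma\gamma'$ whenever $\gamma+\gamma'=\lambda_0$, since this comes from $f_\gamma f_{\gamma'}\Xi$. So it contains the products of all orthogonal pairs of roots. A symmetric form which kills these products has every root as an eigenvector, because $\gamma^\perp$ is spanned by roots. It is therefore a multiple of $(\ ,\ )$, and the image is $S^2_0\ft$.
\end{proof}

The last step uses type $E$. In types $A$ and $D$ the image is smaller, which reflects the fact that Jacobians and Prym varieties deform without the map to $\PP^1$.

\subsection{The quadrics of rank three}

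We now allow all choices of positive roots, keeping $a$ fixed. Each choice gives a family of sections $\sigma_2(\xi)$ of $H=H^0(\FF_\ft(-4))$.

\begin{lem}\label{quad}
No nonzero quadratic form on $H$ vanishes on all these sections.
\end{lem}

\begin{proof}
Fix a root $\gamma_x$ of the right type for each node $x\notin Y$, using the same root for nodes of the same type. The elements of $H$ are the functions
$$\sum_x\frac{t_x\gamma_x}{z-x}\qquad\text{with}\qquad\sum_xt_xx^i\gamma_x=0\quad(i=0,1,2).$$
For a subsystem $\Psi\subset\Phi$, let $H_\Psi$ be the subspace with poles only at nodes of type in $\Psi$. Let $Q$ be a form as in the statement.

The section $\sigma_2(\xi)$ is a polynomial of weight $\eta$ in the $\xi_\gamma$. So $\xi_\eta$ occurs only in the term $\xi_\eta\eta/\eta(a)$. Since $f_\eta$ is central in $\fn^-$, we stay in $\NN$ if we add to $\xi_\eta$ any polynomial of degree $\leq d-4$ vanishing at the points of $Y$ of type $\eta$. This adds an arbitrary element of $H_{\pm\eta}$ to $\sigma_2$. Hence $H_{\pm\eta}$ is $Q$-orthogonal to every $\sigma_2(\xi)$. These span $H$ by Corollary \ref{linear}, so $H_{\pm\eta}\subset\ker Q$. Every root is the highest root for some choice. Therefore $Q$ descends to $\overline H=H/\sum_\gamma H_{\pm\gamma}$.

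The three moments $\sum t_xx^i$, taken over the nodes of each type, embed $\overline H$ in $\mathrm{Rel}\otimes\CC^3$. Here $\mathrm{Rel}$ is the space of linear relations among the positive roots. It is spanned by the relations in the subsystems of type $A_2$.

Let $\Psi$ be generated by $\alpha$ and $\eta'$. The variable $\xi_{\eta'}$ occurs in $\sigma_2$ only through the monomial $\xi_\alpha\xi_{\eta'}$. A computation in $\mathfrak{sl}_3$ gives this term as
$$\pm\frac{\xi_\alpha\xi_{\eta'}}{\eta(a)}\left(\frac\alpha{\alpha(a)}-\frac{\eta'}{\eta'(a)}\right).$$
We may add to $\xi_{\eta'}$ any polynomial $p$ of degree $\leq d-2$ vanishing on $Y$. This changes $\sigma_2$ by an element of $H_\Psi$ which depends linearly on $p$.

We claim that, for general $\xi\in\NN$, the three moments of type $\alpha$ of this element are arbitrary. This is an open condition. It holds for $\xi=\xi_\alpha f_\alpha$, where $\xi_\alpha$ vanishes at all nodes of type $\alpha$ except three, chosen outside $Y$. This proves the claim.

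So the image $\overline H_\Psi$ of $H_\Psi$ is the relation of $\Psi$ tensored with $\CC^3$, and $Q$ vanishes on $\sigma_2(\xi)+\overline H_\Psi$ for general $\xi$. As before we get $\overline H_\Psi\subset\ker Q$. Every subsystem of type $A_2$ arises from some choice of positive roots, so $Q=0$.
\end{proof}

\begin{prop}\label{span}
For every $b$ near $b_0$ with $X_b\in\Hur$, there are finitely many points $p$ of types $\lambda_0,\lambda_1,\lambda_2$, at which $f$ is smooth, whose quadrics $q_p$ span $I(2)$.
\end{prop}

\begin{proof}
By Corollary \ref{linear} and Lemma \ref{quad}, at $b_0$ the elements $\sigma_0$, $\sigma_1$ and $\sigma_2\otimes\sigma_2$ span
\begin{equation}\label{three}
H^0(S^2_0\EE),\qquad H^0(\Lambda^2(\EE(-1))),\qquad S^2H^0(\EE(-2)).
\end{equation}
Finitely many fields suffice. Each $\NN$ is irreducible, so by Lemma \ref{tri} we can choose them among the points where $\chi$ is a submersion. They extend to local sections of $\chi:M_\mu\to\BB_Y$. The spaces \eqref{three} have constant dimension, so they are still spanned for $b$ near $b_0$. By Lemma \ref{smooth}, $f$ is smooth at the resulting points of $P$.

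All these quadrics lie in $I(2)$, because their restrictions to the diagonal $z=w$ are traceless. Let $q\in I(2)$. Its restriction to the diagonal lies in the first space of \eqref{three}. After subtracting a combination of quadrics of type $\lambda_0$, we have $q=(z-w)q'$ with $q'\in\Lambda^2H^0(\EE(-1))$. The restriction of $q'$ to the diagonal lies in the second space. After subtracting quadrics of type $\lambda_1$, we have $q=(z-w)^2q''$ with $q''$ in the third space. This is a combination of quadrics of type $\lambda_2$.
\end{proof}

\section{The singular locus and the Torelli theorem}

Throughout this section $g\geq r^2h^3/2$.

\subsection{The component of $N_{g-c}$}

\begin{thm}\label{main1}
For a general cover in $\Hur$, the locus $\Sing\Theta$ has dimension $g-c$ and has a unique component $Z$ of this dimension. A general point of $Z$ is a double point whose tangent cone has rank $c$. These tangent cones span $I(2)$, and their scheme-theoretic intersection is $\{v_1,\dots,v_n\}$. For a very general cover, $P$ is simple.
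\end{thm}

\begin{proof}
Choose $b$ satisfying Propositions \ref{petri} and \ref{span}. Deform the Cartan field over a small ball $\mathcal U\subset\Hur$ around $X_b$. The locus where $f$ is not smooth is closed analytic and proper over $\mathcal U$, so it still has codimension greater than $2c$ in each fibre. The points of Proposition \ref{span} deform within their strata, since $f$ is smooth there. So \eqref{gg} and the conclusions of both propositions hold throughout $\mathcal U$.

In particular $f$ is generically smooth, and Lemma \ref{theta} applies. Every component of $Z=f^{-1}(\overline{\cS}_{\lambda_0})$ has codimension at most $c$, so it meets the smooth locus of $f$. By Proposition \ref{cones}, $Z$ has pure codimension $c$ and its general points are double points of rank $c$. It is nonempty, and it agrees with $\Sing\Theta$ where $f$ is smooth. The quadrics $q_p$ at the general points of $Z$ lie in $I(2)$. By continuity their span contains $q_p$ for every $p\in Z$, so it is $I(2)$. Lemma \ref{base} gives the intersection.

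Suppose that $P$ is not simple for a very general cover. Then, after shrinking $\mathcal U$, the family splits up to isogeny into two orthogonal factors. So $T_0P=T'\oplus T''$, and the image of the tangent space of $\Hur$ lies in $S^2T'\oplus S^2T''$. This image is spanned by the $v_j^2$, so each $v_j$ lies in $T'$ or in $T''$. Both cases occur, because the $v_j$ span $T_0P$.

By Lemma \ref{base}, the linear relations among the $v_j^2$ are those given by the values on $B$ of the vector fields on $\PP^1$. So a nonzero relation involves at least $n-2$ of them, and some relation involves all of them. Splitting the latter according to $T'$ and $T''$ gives two nonzero relations with disjoint supports. This is impossible for $n>4$.

Now let $P$ be simple. Two subvarieties whose dimensions add up to at least $g$ must meet \cite{barth}. So two distinct components of $Z$ would meet in codimension at most $2c$, hence at some point where $f$ is smooth. But $Z$ is normal at such a point, because $\overline{\cS}_{\lambda_0}$ is normal. Thus $Z$ is irreducible.

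Apart from simplicity, the assertions are constructible conditions on the irreducible variety $\Hur$. They hold at very general points of $\mathcal U$, so they hold on a Zariski open set.
\end{proof}

\begin{thm}\label{main2}
The closure of the image of $\Hur$ in $\cA_g$ is an irreducible component of $N_{g-c}$, of dimension $2g+2r-3$.
\end{thm}

\begin{proof}
By Theorem \ref{main1} and Lemma \ref{base}, the closure lies in $N_{g-c}$ and has dimension $n-3$. We now follow \cite{am}. Let $\tau(t)$ be an arc in the preimage of $N_{g-c}$ in Siegel space, starting at the period matrix of a general cover. The singular loci of dimension $\geq g-c$ along the arc specialize to a set containing $Z$, since $Z$ is the only component of that dimension. So after a base change any $p\in Z$ is a limit of singular points $p(t)$.

Differentiate $\theta(\tau(t),p(t))=0$ and use the heat equation. It follows that $\tau'(t)$ annihilates the Hessian at $p(t)$. Hence the tangent direction of the arc at $t=0$ annihilates $q_p$. The tangent cone of $N_{g-c}$ therefore lies in $I(2)^\perp$, which has dimension $n-3$.
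\end{proof}

\subsection{Reconstruction of the cover}

Let $C=X/\mathrm{Stab}_W(\eta)$. This is a cover of $\PP^1$ of degree $|\Phi|$, whose points off $B$ are the pairs $(x,\gamma)$ with $\gamma$ a root in $\LL_x$. Let $u(x,\gamma)\in P$ be the $J$-torsor with transition function $(z-x)^\gamma$ around $x$.

Near a branch point with monodromy $s_\beta$, write $z=w^2$ and $x=w_0^2$. The transition function $(w_0-w)^\gamma(w_0+w)^{s_\beta\gamma}$ on a fixed annulus extends $u$ to a morphism $u:C\to P$. For $\gamma=\beta$ and $w_0=0$ this function is the constant $(-1)^\beta$, which is a section of $J$ on the whole disc. Its logarithmic derivative in $w_0$ is $-2\beta/w$. So for each $j$ the curve $u(C)$ has a branch through $0$ with tangent $v_j$.

\begin{thm}\label{main3}
For a general cover, $u(C)$ is the only irreducible component through $0$ of
$$D=\{p\in P\ |\ Z+p\subset\Theta\}.$$
Its normalization is $C$, and $C$ has a unique map of degree $|\Phi|$ to $\PP^1$, up to $PGL_2$. Consequently $\Hur\to\cA_g$ is birational onto its image.
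\end{thm}

\begin{proof}
By constructibility we may work with a very general point of $\mathcal U$. If $E_{p+u(x,\gamma)}$ is trivial, then $E_p$ is a Hecke modification of type $\eta$ of the trivial bundle. Under the scaling of $\PP^1$ centred at $x$, such a bundle specializes to $E_\eta$. So it has type $0$ or $\eta$, and $p\notin Z$. This proves that $u(C)\subset D$.

Near $0$ the set $D$ is defined by the functions $\theta(p+\cdot\,)$ for $p\in Z$, whose quadratic terms are the $q_p$. By Theorem \ref{main1}, the projectivized tangent cone of the resulting scheme lies in the reduced set $\{v_1,\dots,v_n\}$. So $D$ has dimension $1$ and multiplicity at most $n$ at $0$. The $n$ branches of $u(C)$ account for all of it.

The derivative of $u$ at $(x,\gamma)$ is the linear form $\omega\mapsto(\omega(x),\gamma)$ on $H^0(\EE)$. Since the scroll $\PP(\EE)$ is embedded, the tangent direction determines $x$ and $\pm\gamma$. As $u(x,-\gamma)=-u(x,\gamma)$, the map $u$ is birational onto its image.

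Consider a second map $C\to\PP^1$ of degree $|\Phi|$. The normalization of the image of $C$ in $\PP^1\times\PP^1$ is an intermediate cover of the first map, of genus at most $(|\Phi|-1)^2$. The reflections are conjugate and generate $W$. So an intermediate cover of degree greater than $1$ is branched at all $n$ points, and has genus greater than $n/2-|\Phi|$. This exceeds the bound. Hence the two maps agree up to $PGL_2$.

Finally, $X$ is the Galois closure of $C\to\PP^1$. Every automorphism of $W$ which preserves the reflections is inner, so the $W$-action is determined as well. Since $D$ depends only on the polarized variety $P$, the period map is injective on a dense open set.
\end{proof}

\subsection{The minimal class}

We use two results on sixfolds. For $E_6$ the map $\Hur\to\cA_6$ is dominant \cite{adfio}. On a very general principally polarized sixfold, $m$ times the minimal curve class is algebraic only if $6$ divides $m$ \cite{egs}.

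\begin{cor}\label{minimal}
The Prym--Tyurin variety of a very general cover of type $E_6$ is simple and has $\dim\Sing\Theta=g-8$, but $m[\Theta]^{g-1}/(g-1)!$ is algebraic only if $6$ divides $m$.
\end{cor}

\begin{proof}
Take a very general cover $X'$ with $24$ branch points, and let $P'$ be its sixfold. Replace one branch point by a cluster of $2(g-6)+1$ points with the same monodromy, and let the cluster shrink. The curves $X$ have a limit of compact type, namely $X'$ with hyperelliptic tails. So the varieties $P$ have a limit $P_0\in\cA_g$.

Collapsing a disc around the cluster embeds $H^1$ of the sheaf $\LL$ of $X'$, modulo torsion, in the lattice of $P_0$. The embedding respects the Hodge structures and the cup products. As the first lattice is unimodular, $P_0=P'\times P''$ with the product polarization. An algebraic cycle of class $m[\Theta]^{g-1}/(g-1)!$ on the very general $P$ specializes to $P_0$. Its push-forward to $P'$ has $m$ times the minimal class, so $6$ divides $m$.
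\end{proof}

\section{Open questions}

\subsection{Small dimensions}

Our proof needs $g$ to be large. We expect Theorems \ref{main1} and \ref{main2} to hold as soon as $g$ is a little larger than $c$. It would also be good to know whether $\Sing\Theta=Z$ for a general cover, and what the cohomology class of $Z$ is.

\subsection{A converse}

The codimensions $4,6,8,10,14$ are those of the singular loci of $\Theta_G$ in types $A,D,E_6,E_7,E_8$. Fix $k$ and let $g$ be large. Is every simple principally polarized abelian variety with $\dim\Sing\Theta\geq g-k$ a limit of Prym--Tyurin varieties of one of these five types?

\end{document}
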